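\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
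\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Calder\'on problem for Dirac operators with smooth coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a formally self-adjoint operator of Dirac type, with chiral boundary conditions, on a compact smooth manifold of dimension $n\ge2$. We show that its Cauchy data on an arbitrary open subset of the boundary determine the manifold, the conformal class, the bundle and the operator, up to the natural gauge. The rank and the Hermitian potential are arbitrary, and we assume neither analyticity nor any condition on the spectrum. In particular, the boundary conjugation map of a twisted Dirac operator $D_A-m$ with $m\neq0$ determines a smooth metric and twisted spin connection in every dimension. This removes the real-analyticity hypothesis from a theorem of Valero, as well as its restrictions in dimension $2$. Corresponding results hold for $m=0$ and for MIT boundary conditions.
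\end{abstract}

\tableofcontents

\section{Introduction}

Calder\'on \cite{Cal} asked whether the conductivity of a body can be found from electrical measurements on its surface. In geometric terms, the question is whether the Cauchy data of harmonic functions determine a compact Riemannian manifold with boundary. One can ask the same of any natural elliptic operator. For the twisted Dirac equation $(D_A-m)u=0$ with chiral boundary conditions, Valero \cite{Val1} encoded the Cauchy data in an operator of order $0$, the boundary conjugation map. He proved that for $m\ne0$ this map determines the metric and the twisted spin connection, provided that all the data are real-analytic.

In this paper we solve the problem for $C^\infty$ data. We do so for all formally self-adjoint operators of Dirac type, in all dimensions $n\ge2$, with measurements on any open subset of the boundary.

For the scalar Laplacian, uniqueness for real-analytic metrics is due to Lee, Lassas, Taylor and Uhlmann \cite{LeeU,LU,LTU}. Their methods were adapted to the conformal Laplacian in \cite{LLS2} and to the connection Laplacian in \cite{GK}. The smooth case in dimensions $n\ge3$ was settled only recently, in a preprint of OpenAI \cite{OA1}. A companion preprint \cite{OA2} treats the connection Laplacian, without potential, on the trivial bundle of rank two, again for $n\ge3$. For recent work on scalar equations with a potential, see \cite{CJLT,CLLT}. These results do not apply to the Dirac equation. Indeed, $D_A^2-m^2$ contains a matrix potential, and the solutions of $(D_A-m)u=0$ supply only part of its Cauchy data.

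For Dirac operators on domains of $\R^3$, potentials are recovered in \cite{NT,ST}, and systems of Dirac type on a known Riemann surface are recovered from full Cauchy data in \cite{AGTU}. Kurylev and Lassas \cite{KL} reconstruct a smooth Dirac bundle from data at all frequencies. At a fixed frequency and with unknown geometry, the best results that we know of are those of \cite{Val1} and its sequel \cite{Val2}. The latter concerns $m=0$ and MIT boundary conditions. It recovers the conformal class of a locally conformally real-analytic metric and, when $n\ge3$, a real-analytic connection.

\subsection{Main Results}

Throughout, $(M,g)$ is a compact connected Riemannian manifold of dimension $n\ge2$ with non-empty boundary and inward unit normal $\nu$. All data are smooth up to the boundary. Let $\cE$ be a Hermitian bundle with a Clifford multiplication $\gamma$. An operator \emph{of Dirac type} is a formally self-adjoint first-order operator $P$ on $\cE$ with $[P,f]=\gamma(df)$ for all functions $f$. An example is $D_A+V$, where $V$ is any Hermitian endomorphism.

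A \emph{chiral splitting} is an orthogonal decomposition $\cE|_{\pa M}=\bV^+\oplus\bV^-$ whose summands are interchanged by $\gamma(\nu)$ and preserved by $\gamma(\xi)$ for $\xi\perp\nu$. We write $\bB^\pm$ for the projections. For a non-empty open set $\sU\subseteq\pa M$, the local Cauchy data are
\[
\cC_{P,\sU}:=\big\{u|_{\sU}\ :\ u\in C^\infty(M,\cE),\ Pu=0,\ \bB^+u\in C_c^\infty(\sU,\bV^+)\big\}.
\]
If $0$ is not a chiral eigenvalue of $P$, this set is the graph of the local boundary conjugation map $\Theta_{P,\sU}:\bB^+u\mapsto\bB^-u|_{\sU}$ of \cite{Val1}.

Consider two sets of data $(M_i,g_i,\cE_i,P_i,\bV_i^\pm)$ whose boundaries are identified along $\sU$. We say that their Cauchy data are \emph{equivalent via $\chi$} if $\chi:\cE_1|_{\sU}\to\cE_2|_{\sU}$ is a unitary isomorphism with
\begin{equation}\label{eq:hyp}
\chi\gamma_1(\nu_1)=\gamma_2(\nu_2)\chi,\qquad \chi\bV_1^\pm=\bV_2^\pm,\qquad \chi\,\cC_{P_1,\sU}=\cC_{P_2,\sU}.
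\end{equation}
No relation between the boundary metrics is assumed. Our first result is a boundary determination theorem. The local forms in its statement are defined in \eqref{eq:localform}.

\begin{bigtheorem}\label{thm:A}
Suppose that the Cauchy data are equivalent via $\chi$. Then $g_2=c^2g_1$ on $T\sU$ for a constant $c>0$. Near each point of $\sU$ there are boundary charts that agree on $\sU$, and frames that correspond on $\sU$ under $c^{-(n-1)/2}\chi$, in which the local forms of $P_1$ and $P_2$ have the same Taylor series along $\sU$.
\end{bigtheorem}

The main result of the paper is the following.

\begin{bigtheorem}\label{thm:B}
Suppose that the Cauchy data are equivalent via $\chi$. Then there are a conformal diffeomorphism $F:M_1\to M_2$ and a bundle isomorphism $J:\cE_1\to\cE_2$ covering $F$, both smooth up to the boundary, such that
\begin{equation}\label{eq:equiv}
\int_{M_2}\ip{P_2Ju}{Jv}\,dV_{g_2}=\int_{M_1}\ip{P_1u}{v}\,dV_{g_1}\qquad\text{for all }u,v\in C^\infty(M_1,\cE_1).
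\end{equation}
Moreover $F|_{\sU}=\id$, $J|_{\sU}=c^{-(n-1)/2}\chi$, and $J\bV_1^\pm=\bV_2^\pm$ over the whole boundary.
\end{bigtheorem}

Conversely, such a $J$ maps solutions to solutions, and so it identifies the Cauchy data. Theorem \ref{thm:B} therefore describes the non-uniqueness exactly. For the Dirac operators of Dirac bundles it takes a more geometric form.

\begin{bigtheorem}\label{thm:C}
In Theorem \ref{thm:B}, let $P_i=D_i-m_i$, where $D_i$ is the Dirac operator of a Dirac bundle $(\cE_i,\gamma_i,\nabla^i)$ and $m_i$ is a real function. If $n=2$, assume that $m_1\ne0$ on a dense set. Write $F^*g_2=e^{2\varphi}g_1$. Then $m_1=e^\varphi\,m_2\circ F$, and $\Phi:=e^{(n-1)\varphi/2}J$ is a unitary isomorphism of Dirac bundles from $\cE_1$ to the conformal rescaling \eqref{eq:conf} of $F^*\cE_2$, with $\Phi|_{\sU}=\chi$.

In particular, if $m_1=m_2$ is a non-zero constant, then $F$ is an isometry and $\Phi^*\nabla^2=\nabla^1$.
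\end{bigtheorem}

The extra hypothesis for $n=2$ cannot be omitted; see Example \ref{ex}. In the setting of \cite{Val1} we obtain the following.

\begin{corollary}\label{cor:spin}
For $i=1,2$, let $M_i$ be a smooth spin manifold of dimension $n\ge2$, let $\bS_i$ be a spinor bundle with a chirality operator, and let $A_i$ be a smooth unitary connection on a Hermitian bundle $E_i$. Suppose that, for some real $m\neq0$, the local boundary conjugation maps of $D_{A_i}-m$ are defined and equivalent in the sense of \cite[Definition 2.2]{Val1}. Then there is a unitary isomorphism $\Phi:\bS_1\otimes E_1\to\bS_2\otimes E_2$ which covers an isometry fixing $\sU$ and intertwines the twisted spin connections. Moreover, $A_2$ is gauge equivalent to the tensor product of $A_1$ with a flat line bundle whose holonomy lies in $\{\pm1\}$.
\end{corollary}

Besides analyticity, this removes two further hypotheses from the reconstruction theorem of \cite{Val1}: that $m^2$ is not a Dirichlet eigenvalue of $D_{A_i}^2$, and that there is no auxiliary connection when $n=2$. The next corollary similarly removes the analyticity hypotheses of \cite{Val2}. It needs no chiral splitting. The MIT maps are recalled in Section \ref{sec:bc}.

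\begin{corollary}\label{cor:MIT}
Let $P_1,P_2$ be of Dirac type and let $\sU$ be connected. Suppose that a unitary isomorphism $\chi$ with $\chi\gamma_1(\nu_1)=\gamma_2(\nu_2)\chi$ intertwines their local MIT boundary conjugation maps. If $n=2$, assume as in \cite{Val2} that the metrics on $\sU$ agree up to a constant factor. Then the conclusions of Theorem \ref{thm:B} hold, apart from the one about $\bV_i^\pm$. So do those of Theorem \ref{thm:C}, for operators as in that theorem.
\end{corollary}

The outline of our proof follows \cite{OA1,OA2}. From \cite{OA1} we take the plan of enlarging a maximal matched region by continuing a mixed Green's kernel to shrinking spheres, and of using its flux to improve a temporary bound on the difference of the operators. From \cite{OA2} we take the normalization by frames of solutions and by trace coordinates. That paper also observes that a matrix-valued first moment is governed by the conformal Killing operator, which has finite type for $n\geq3$.

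The central estimate here is different. Those papers bound the flux uniformly, by an angular coercivity estimate. We prove only a polynomial bound, by a multiplier identity of Morawetz type for an ultrahyperbolic operator on a product of negatively curved manifolds. We make up for the loss by using moments of high order, which we control one order at a time. This handles arbitrary ranks and potentials, and it also works for $n=2$. No result of \cite{OA1,OA2,Val1,Val2} is used in the proofs.

The paper is organized as follows. Section \ref{sec:prelim} collects facts about Dirac operators and proves an extension theorem of Hartogs type. Theorem \ref{thm:A} is proved in Section \ref{sec:bdry}. Section \ref{sec:local} contains the local continuation theorem that replaces analytic continuation. In Section \ref{sec:global} we deduce Theorems \ref{thm:B} and \ref{thm:C} and the corollaries.

\section{Preliminaries}\label{sec:prelim}

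We introduce local forms of our operators in Section \ref{sec:dirac} and recall the boundary value problems in Section \ref{sec:bc}. Section \ref{sec:carleman} deals with functions of two variables that solve a Dirac equation in each.

\subsection{Dirac bundles and operators of Dirac type}\label{sec:dirac}

Our convention is that $\gamma(\xi)$ is skew-Hermitian and $\gamma(\xi)^2=-|\xi|^2$. We denote the rank of $\cE$ by $N$. An operator of Dirac type satisfies Green's formula
\begin{equation}\label{eq:green}
\int_M\big(\ip{Pu}{v}-\ip{u}{Pv}\big)\,dV=-\int_{\pa M}\ip{\gamma(\nu)u}{v}\,dS.
\end{equation}
A \emph{Dirac bundle} carries in addition a unitary connection $\nabla$ for which $\gamma$ is parallel. Its Dirac operator is $D=\sum\gamma(e_j)\nabla_{e_j}$; see \cite[\S II.5]{LM}. The same Hermitian bundle is a Dirac bundle for the metric $e^{-2\varphi}g$, with (cf.\ \cite{Hij})
\begin{equation}\label{eq:conf}
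\bar\gamma=e^{\varphi}\gamma\ \text{ on covectors},\qquad \bar\nabla_X=\nabla_X+\tfrac14[\gamma(X),\gamma(d\varphi)],\qquad \bar D=e^{\frac{n+1}2\varphi}De^{-\frac{n-1}2\varphi}.
\end{equation}

Take a chart $x=(x',x^n)$ and a frame of $\cE$, not necessarily orthonormal. The \emph{local form} $\sP$ of $P$ is defined by
\begin{equation}\label{eq:localform}
\int\ip{Pu}{v}\,dV=\int v^*\sP u\,dx,\qquad \sP=\sum_{j=1}^n s^j\pa_j+s^0.
\end{equation}
It is formally self-adjoint for $dx$. Thus $s^1,\dots,s^n$ are skew-Hermitian and $\sum\pa_js^j=s^0-(s^0)^*$. We write $s(\xi)=\sum s^j\xi_j$. Condition \eqref{eq:equiv} says that $P_1$ and $P_2$ have the same local forms in corresponding charts and frames. We also put
\[
Q:=(s^n)^{-1}\sP=\pa_n+\sum_{a<n}\kappa^a\pa_a+\kappa^0,\qquad \kappa(\xi'):=\sum_{a<n}\kappa^a\xi_a.
\]
Operators and derivatives that involve only $\pa_1,\dots,\pa_{n-1}$ will be called \emph{tangential}.

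In a chart, we normalize the metric within its conformal class by $g^{nn}=1$. The matrix $q(\xi)=\xi_n+\kappa(\xi')$ is similar to $\gamma(dx^n)^{-1}\gamma(\xi)$, so the Clifford relations give
\begin{equation}\label{eq:cliff}
\tr q(\xi)=N\sum_j g^{nj}\xi_j,\qquad \Big(2\sum_j g^{nj}\xi_j-q(\xi)\Big)q(\xi)=|\xi|_g^2.
\end{equation}
Hence the $g^{ij}$ are polynomials in the entries of the $\kappa^a$, and
\[
L:=\Big(2\sum_j g^{nj}\pa_j-\pa_n-\sum_{a<n}\kappa^a\pa_a\Big)Q
\]
has the scalar principal part $\sum g^{ij}\pa_i\pa_j$. For real $\xi'\neq0$, the matrix $-\kappa(\xi')$ is diagonalizable. Its eigenvalues are the two roots $\xi_n$ of $\sum g^{ij}\xi_i\xi_j=0$, each with multiplicity $N/2$.

The matrices $I,\kappa^1,\dots,\kappa^{n-1}$ are linearly independent over $\bC$. Consequently, if $\kappa'(\xi')$ is linear in $\xi'$, then
\begin{equation}\label{eq:prop}
\kappa'(\xi')\in\bC\,\kappa(\xi')\ \text{ for all real }\xi'\quad\Longrightarrow\quad\kappa'\in\bC\,\kappa .
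\end{equation}

Aronszajn's theorem \cite{Aro} concerns smooth second-order elliptic systems with real scalar principal part. It implies that a solution on a connected open set is zero if it vanishes on a non-empty open subset. This applies to $Pu=0$ through $L$. Extending by zero, we see that a solution of $Pu=0$ which vanishes on a non-empty open subset of $\pa M$ is also zero. We refer to both statements as unique continuation.

\subsection{Chiral and MIT boundary conditions}\label{sec:bc}

Chiral splittings correspond to chirality operators $\Pi$ along $\pa M$, that is, to Hermitian involutions anticommuting with $\gamma$. The correspondence is $\bB^+-\bB^-=\gamma(\nu)\Pi$. The condition $\bB^+u=0$ is elliptic, because $\gamma(\nu)^{-1}\gamma(\xi)$ interchanges $\bV^\pm$ for $\xi\perp\nu$. It is self-adjoint, because $\gamma(\nu)\bV^-=(\bV^-)^\perp$. The standard theory \cite[Ch.~XX]{Hor}, \cite{BB} gives the following. For $l\ge0$ the map
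\[
u\mapsto(Pu,\bB^+u),\qquad H^{l+1}(M,\cE)\to H^l(M,\cE)\oplus H^{l+1/2}(\pa M,\bV^+),
\]
is Fredholm of index zero. Its kernel $\cN$ consists of smooth sections, and its range is the set of pairs $(h,f)$ with
\begin{equation}\label{eq:fred}
\int_M\ip{h}{z}\,dV+\int_{\pa M}\ip{\gamma(\nu)f}{z}\,dS=0\qquad\text{for all }z\in\cN.
\end{equation}

If $\cN=0$, let $G$ be the inverse of $P$ under the condition $\bB^+u=0$. In charts and frames we write the solution of $\sP u=f$ as $u(y)=\int G(x,y)f(x)\,dx$, so that $x$ is the source point. Then $G(x,y)^*=G(y,x)$. Off the diagonal, the columns of $G$ are annihilated by $Q$ acting in $y$, and its rows by the complex conjugate operator $\bar Q$ acting in $x$. In the interior $G$ is pseudodifferential of order $-1$, so locally
\begin{equation}\label{eq:Gbound}
|\pa^\alpha_{x,y}G(x,y)|\le C_\alpha|x-y|^{1-n-|\alpha|}.
\end{equation}

\begin{remark}\label{rem:systems}
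In Section \ref{sec:global} we shall glue two local forms without gluing the fibre metrics. The result consists of a bundle, a Hermitian form given locally by smooth operators $\sP$, and a smooth subbundle $\bV^-$ over the boundary. At each single point, $s(\xi)$ and $\bV^-$ are those of an operator of Dirac type with a chiral splitting. We call such an object a \emph{Dirac system}. Ellipticity, self-adjointness of the boundary condition and \eqref{eq:cliff} are pointwise properties. A Dirac system therefore has a smooth conformal class, and what we have said about $Q$, $L$, unique continuation, the Fredholm property and $G$ applies to it.
\end{remark}

Finally, let $\bW^\pm$ be the $\pm1$ eigenbundles of $i\gamma(\nu)$. The MIT problem prescribes the $\bW^+$ component of a solution. It is elliptic, and the adjoint problem prescribes the $\bW^-$ component. Both have trivial kernel by \eqref{eq:green} and unique continuation, so both are uniquely solvable. Sending the prescribed component to the other one defines pseudodifferential operators on $\pa M$. Their localizations are denoted by $\Theta^\pm:C_c^\infty(\sU,\bW^\pm)\to C^\infty(\sU,\bW^\mp)$, and $\Theta^+$ is the local MIT boundary conjugation map of \cite{Val2}. By \eqref{eq:green}, $\Theta^-$ is the formal adjoint of $\Theta^+$ with respect to $dS$.

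\subsection{Carleman weights and product solutions}\label{sec:carleman}

Let $\Omega\subset\R^n$ be bounded and open, and let $Q$ be defined near $\overline\Omega$. We call a real function $\phi\in C(\overline\Omega)$ a \emph{Carleman weight} for $Q$ if, for all large $\lambda$,
\begin{equation}\label{eq:carl}
\lambda^{1/2}\|e^{\lambda\phi}u\|_{L^2}\le C\|e^{\lambda\phi}Qu\|_{L^2},\qquad u\in C_c^\infty(\Omega,\bC^N).
\end{equation}
Such a function is also a Carleman weight for $\bar Q$. Given any metric in the conformal class, H\"ormander's condition on a smooth function $\phi$ reads
\begin{equation}\label{eq:horm}
d\phi\ne0,\qquad \nabla^2\phi(e_0,e_0)+\nabla^2\phi(e,e)>0\quad\text{for }e_0=\nabla\phi/|\nabla\phi|\text{ and all unit }e\perp e_0.
\end{equation}
The use of two weights in the next lemma is a device of Burq \cite{Bur} for avoiding critical points.

\begin{lemma}\label{lem:carl}
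Let $\phi=\max(\phi',\phi'')$, where $\phi',\phi''$ are smooth. Suppose that each of them satisfies \eqref{eq:horm} at all points of $\overline\Omega$ where it equals $\phi$. Then $\phi$ is a Carleman weight.
\end{lemma}

\begin{proof}
First let $\phi'=\phi''$. Put $\Lambda=(\lambda^2-\Delta)^{1/2}$ and $L_\phi=e^{\lambda\phi}Le^{-\lambda\phi}$, and define $Q_\phi$ likewise. H\"ormander's estimate \cite[Ch.~XXVIII]{Hor} states that $\lambda^{1/2}\|\Lambda v\|\le C\|L_\phi v\|$ for $v$ supported near $\overline\Omega$. It is insensitive to matrix terms of lower order. Apply it to $\zeta\Lambda^{-1}v$, where $v\in C_c^\infty(\Omega)$ and $\zeta$ is a cutoff equal to $1$ near $\overline\Omega$. The commutator $[L_\phi,\zeta\Lambda^{-1}]$ is bounded on $L^2$ uniformly in $\lambda$. Hence
\[
\lambda^{1/2}\|v\|\le C\|\Lambda^{-1}L_\phi v\|+C\|v\|\le C\|Q_\phi v\|+C\|v\|,
\]
which gives \eqref{eq:carl}.

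In general, take cutoffs $\zeta',\zeta''$ equal to $1$ on $\{\phi'=\phi\}$ and $\{\phi''=\phi\}$, supported where the respective weights satisfy \eqref{eq:horm}. Add the estimates for $\zeta'u$ and $\zeta''u$. The commutator terms are at most $C\|e^{\lambda\phi}u\|$, and they are absorbed for large $\lambda$.
\end{proof}

Given operators $Q_1,Q_2$, a \emph{product solution} is a matrix function $K(x,y)$ with $\bar Q_1K=Q_2K=0$. Here $\bar Q_1$ acts in $x$ on the rows and $Q_2$ acts in $y$ on the columns, so the two operators commute. Since $(\bar L_1+L_2)K=0$, product solutions are smooth and obey unique continuation. The proof of the following result is modelled on the $\bar\pa$ proof of Hartogs' theorem. Compare \cite[\S3]{OA1} for second-order equations.

\begin{proposition}\label{prop:hartogs}
Let $\phi_i$ be a Carleman weight for $Q_i$ on $\Omega_i$, and put $\phi(x,y)=\phi_1(x)+\phi_2(y)$. Let $K$ be a product solution on $(\Omega_1\times\Omega_2)\setminus S$, where $S$ is relatively closed. Suppose that $S\cap\{\phi\ge\sigma\}$ is a compact subset of $\Omega'\times\Omega_2$, where $\Omega'\Subset\Omega_1$ is open. Then for each $\sigma'>\sigma$ there is a product solution on $\{\phi>\sigma'\}$ that equals $K$ wherever $x\notin\overline{\Omega'}$.
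\end{proposition}

\begin{proof}
Choose $\zeta\in C_c^\infty(\Omega'\times\Omega_2)$ equal to $1$ near $S\cap\{\phi\ge\sigma\}$. Then $K'=(1-\zeta)K$ is smooth on $\{\phi>\sigma\}$. Let $\zeta'$ be smooth, supported in $\{\phi>\sigma\}$ and equal to $1$ on $\{\phi\ge\sigma'\}$. The functions $f_1=\zeta'\bar Q_1K'$ and $f_2=\zeta'Q_2K'$ lie in $C_c^\infty(\Omega'\times\Omega_2)$, and $h=Q_2f_1-\bar Q_1f_2$ is supported in $\{\phi\le\sigma'\}$. Writing $\|\cdot\|_\lambda=\|e^{\lambda\phi}\cdot\|_{L^2}$, we have $\|h\|_\lambda\le Ce^{\lambda\sigma'}$.

In $L^2(\Omega',e^{2\lambda\phi_1}dx)$, let $\pi_\lambda$ be the orthogonal projection onto $(\bar Q_1C_c^\infty(\Omega'))^\perp$. By \eqref{eq:carl}, the rules $E_\lambda\bar Q_1u=u$ and $E_\lambda\pi_\lambda=0$ define operators $E_\lambda$ on this space, bounded uniformly in $\lambda$. They take values in $H^1_0(\Omega')$ and satisfy $\bar Q_1E_\lambda=1-\pi_\lambda$. This identity persists on $\Omega_1$ after extension by zero. Both $E_\lambda$ and $\pi_\lambda$ act in $x$ on the rows, so they commute with $Q_2$. Hence $v_\lambda=E_\lambda f_1$ satisfies
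\[
\bar Q_1v_\lambda=f_1-\pi_\lambda f_1,\qquad Q_2v_\lambda=f_2+E_\lambda h,\qquad Q_2\pi_\lambda f_1=\pi_\lambda h .
\]
The function $\pi_\lambda f_1$ has compact support in $y$, so \eqref{eq:carl} in $y$ gives $\|\pi_\lambda f_1\|_\lambda\le Ce^{\lambda\sigma'}$. Then \eqref{eq:carl} in $x$ gives
\[
\|v_{\lambda+1}-v_\lambda\|_\lambda\le C\|\pi_{\lambda+1}f_1-\pi_\lambda f_1\|_\lambda\le Ce^{\lambda\sigma'}.
\]
As $\lambda\to\infty$ through the integers, $v_\lambda$ therefore converges in $L^2_{\rm loc}(\{\phi>\sigma'\})$. The limit $v$ satisfies $\bar Q_1v=f_1$ and $Q_2v=f_2$, and it vanishes for $x\notin\overline{\Omega'}$. The required solution is $K'-v$.
\end{proof}

\section{Boundary determination}\label{sec:bdry}

In this section we prove Theorem \ref{thm:A}. We identify the two bundles over $\sU$ by $\chi$ and write $\cC$ for the common Cauchy data. We first compare the boundary measures. We then test Green's formula on oscillating solutions, in the manner of Kohn and Vogelius \cite{KV}.

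\subsection{The boundary measure and oscillating solutions}

\begin{lemma}\label{lem:measure}
The function $\mu=dS_{g_2}/dS_{g_1}$ is constant on $\sU$.
\end{lemma}

\begin{proof}
Consider the smooth sections over $\sU$ whose $\bV^+$ component has compact support. On this space put $\omega_i(f,f')=\int_{\sU}\ip{\gamma(\nu)f}{f'}\,dS_{g_i}$. The integrand has compact support.

We claim that $\cC$ is its own annihilator for $\omega_i$. It is isotropic by \eqref{eq:green}. Suppose that $\omega_i(f,\cC)=0$. Since $\cN_i|_{\sU}\subset\cC$, condition \eqref{eq:fred} shows that some element of $\cC$ has the same $\bV^+$ component as $f$. Subtracting it, we may assume that $\bB^+f=0$. By \eqref{eq:fred} again, $f$ then annihilates every element of $C_c^\infty(\sU,\bV^+)$ that annihilates the finite-dimensional space $\cN_i|_{\sU}$. Hence $f\in\cN_i|_{\sU}$, which proves the claim.

Since $\omega_2(f,f')=\omega_1(\mu f,f')$, the claim gives $\mu\,\cC\subset\cC$. Thus $\omega_1(b(\mu)\cC,\cC)=0$ for all polynomials $b$, and by approximation for all smooth $b$. It follows that $b(\mu)\cC\subset\cC$. If $\mu$ were not constant, we could make $b(\mu)$ equal to $0$ on one open set and to $1$ on another. This is impossible, because $\cC\ne0$ and a non-zero element of $\cC$ vanishes on no open set.
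\end{proof}

Take a boundary chart over $\sU$ in which $g^{na}=0$ for $a<n$, and a frame that is orthonormal on the boundary. For $\xi'\ne0$, the matrix $i\kappa(\xi')$ at $x^n=0$ is Hermitian with eigenvalues $\pm|\xi'|$, where $|\xi'|$ is the norm at $(x',0)$. Let $\bE_{\xi'}$ be its positive eigenbundle. Since $s^n$ anticommutes with $\kappa(\xi')$ there,
\begin{equation}\label{eq:swap}
s^n\bE_{\xi'}=\bE_{-\xi'}=\bE_{\xi'}^\perp.
\end{equation}

\begin{lemma}\label{lem:osc}
Let $e$ be a compactly supported section of $\bE_{\xi'}$, let $\zeta$ be a cutoff equal to $1$ near $0$, and let $l\geq1$. There is a finite sum
\[
v=\zeta(x^n)\exp\big(i\lambda x'\cdot\xi'-\lambda|\xi'|x^n\big)\Big(e(x')+\sum_{j\ge1}\lambda^{-j}e^{(j)}(x',\lambda x^n)\Big),
\]
with $e^{(j)}(x',z)$ polynomial in $z$ and zero for $x'\notin\operatorname{supp}e$, which has the following property. There are solutions of $Pu=0$ with $\bB^+u\in C_c^\infty(\sU,\bV^+)$ and $\|u-v\|_{C^1(M)}=O(\lambda^{-l})$ as $\lambda\to\infty$.
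\end{lemma}

\begin{proof}
Expand the coefficients of $Q$ in powers of $x^n=z/\lambda$. The equation $Qv=0$ then prescribes $(\pa_z+i\kappa(\xi')-|\xi'|)e^{(j)}$ as a polynomial in $z$ determined by the earlier terms. Each such equation has a polynomial solution. With enough terms, $Pv=O(\lambda^{-l})$ in any given Sobolev norm.

Elements of $\cN$ are determined by their restrictions to $\sU$. Hence \eqref{eq:fred} can be met for every $h$ by taking $f$ in a fixed finite-dimensional subspace of $C_c^\infty(\sU,\bV^+)$, with $\|f\|\le C\|h\|_{L^2}$. We solve this problem for $h=Pv$ and subtract the solution from $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Let $c^{n-1}$ be the constant of Lemma \ref{lem:measure}. Replacing $(g_2,P_2)$ by $(c^{-2}g_2,cP_2)$ multiplies the form \eqref{eq:localform} by $c^{1-n}$ and does not change the Cauchy data. We may therefore assume that $c=1$, both here and in the proof of Theorem \ref{thm:B}. We call a function \emph{flat} if it vanishes to infinite order on the boundary.

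On each manifold, choose a function $x^n$ with $x^n=0$ and $\pa_\nu x^n=1$ on the boundary, such that $\Div(|dx^n|^{n-2}\nabla x^n)$ is flat. This non-characteristic Cauchy problem is solved by a formal power series and Borel's lemma; compare the normalization in \cite{LLS2}. Extend common coordinates $x'$ from $\sU$ so that they are constant along $\nabla x^n$. The normalized metric is then $(dx^n)^2+h_i$, where $h_i$ is a metric on the level sets. Its Laplacian applied to $x^n$ is $\pa_n\log\sqrt{\det h_i}$, and this is flat. As the boundary measures agree, we conclude that
\begin{equation}\label{eq:det}
\det h_1-\det h_2\quad\text{is flat}.
\end{equation}
Next, extend a common orthonormal frame on $\sU$ to a frame of $\cE_i$ whose members $u$ have $P_iu$ flat. Then $s_i^0$ and $\sum_j\pa_js_i^j$ are flat, and $s_1^n=s_2^n$ on the boundary.

Apply Lemma \ref{lem:osc} on the two manifolds, with the same $\xi'$ and with amplitudes $e_1,e_2$. Since $\cC$ is isotropic,
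\begin{equation}\label{eq:iso}
\int_{x^n=0}v_2^*s^nv_1\,dx'=O(\lambda^{-l}).
\end{equation}
Letting $\lambda\to\infty$ and using \eqref{eq:swap}, we see that the two bundles $\bE_{\xi'}$ coincide. Thus $\kappa_2(\xi')$ is a positive multiple of $\kappa_1(\xi')$ on the boundary. By \eqref{eq:prop} the factor does not depend on $\xi'$. It equals $1$, by \eqref{eq:det} and the identity $\kappa_i(\xi')^2=-|\xi'|^2_{h_i}$. Hence $h_1=h_2$ and $s_1^a=s_2^a$ on the boundary.

Suppose inductively that $s_2^a-s_1^a=(x^n)^j\beta^a(x')+O((x^n)^{j+1})$ for $a<n$, where $j\ge1$. Since $\sum_l\pa_ls^l_i$ is flat, we have $s_2^n-s_1^n=O((x^n)^{j+1})$. Green's formula and \eqref{eq:iso} give
\[
O(\lambda^{-l})=\int v_2^*(\sP_2-\sP_1)v_1\,dx=i\,j!\,\lambda^{-j}\int\frac{e_2^*\beta(\xi')e_1}{(2|\xi'|)^{j+1}}\,dx'+O(\lambda^{-j-1}),
\]
where $\beta(\xi')=\sum\beta^a\xi_a$. Taking $l>j$, we find that $\beta(\xi')\bE_{\xi'}\subset\bE_{\xi'}^\perp$. By \eqref{eq:swap}, the matrix $\dot\kappa(\xi')=(s^n)^{-1}\beta(\xi')$ preserves $\bE_{\xi'}$. Replacing $\xi'$ by $-\xi'$ shows that it also preserves $\bE_{-\xi'}$, so it commutes with $\kappa(\xi')$.

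The coefficient of $(x^n)^j$ in the real scalar $\kappa_2(\xi')^2-\kappa_1(\xi')^2$ is therefore $2\kappa(\xi')\dot\kappa(\xi')$. By \eqref{eq:prop}, $\dot\kappa=b\kappa$ for a real function $b(x')$. Then $h_2^{-1}=(1+2b(x^n)^j)h_1^{-1}+O((x^n)^{j+1})$, and \eqref{eq:det} forces $b=0$. Thus $\beta=0$, which completes the induction. \qed

\section{Continuation across a hypersurface}\label{sec:local}

This section is devoted to the following local theorem.

\begin{theorem}\label{thm:local}
For $i=1,2$, let $\sP_i$ and $G_i$ be the local form and the Green's kernel of an invertible Dirac system, in an interior chart with range $\Omega\ni0$. Let $B\subset\Omega$ be an open set that contains one side of a smooth hypersurface near its point $0$. Let $\mathcal S$ be a vector space of pairs $(u_1,u_2)$ with $\sP_iu_i=0$ in $\Omega$. Assume the following.
\begin{enumerate}
\item[(1)] We have $\sP_1=\sP_2$ on $B$, $G_1=G_2$ on $B\times B$, and $u_1=u_2$ on $B$ for all pairs in $\mathcal S$.
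\item[(2)] In any chart and frame, the tangential derivatives of $u_1$ at $0$, up to any finite order, take arbitrary values as the pair ranges over $\mathcal S$.
\end{enumerate}
Then there are a local diffeomorphism $F$ and an invertible matrix function $J$ on a neighbourhood of $0$, both equal to the identity on $B$, such that $u_2\circ F=Ju_1$ there for all pairs in $\mathcal S$.
\end{theorem}

We shall measure the discrepancy between the two systems by a differential operator $R$, and compare it with a small function $r$. Assuming that $|R|\le r^{k-2}$, we continue a mixed Green's kernel to within distance $r$ of the diagonal, and deduce that $|R|\le C_*r^{k-1}$. This improvement will force $R$ to vanish near $0$.

\subsection{Normalizations}

Fix $k=10(n+10)$. After a linear change of coordinates, the metrics are Euclidean at $0$, and $B$ contains a ball in $\{x^n>0\}$ with $0$ on its boundary. We use matrix-valued pairs whose columns lie in $\mathcal S$. Choose such a pair with $u_1^0(0)=I$, and use $u_i^0$ as the frame on side $i$. Then $u_i^0=I$, so $\sP_i$, $Q_i$ and $L_i$ have no terms of order zero. For tangential multi-indices with $1\le|\alpha|\le k+2$, choose pairs $(u_1^\alpha,u_2^\alpha)$ such that
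\[
\pa^\beta u_1^\alpha(0)=\delta^{\alpha\beta}I\qquad\text{for all tangential }\beta\text{ with }|\beta|\le k+2.
\]
The $n-1$ solutions with $|\alpha|=1$ have the form $x^aI-x^n\kappa^a(0)+O(|x|^2)$. We denote their list by $\mathbf u_i$. Put
\[
\cL(Z^1,\dots,Z^{n-1})=N^{-1}\re\big(\tr Z^1,\dots,\tr Z^{n-1},\tr(\kappa^1(0)Z^1)\big)\in\R^n.
\]
The maps $\cL(\mathbf u_i)$ agree on $B$, and their differential at $0$ is the identity. After a change of coordinates on side $2$ which is the identity on $B$, we may assume that $\cL(\mathbf u_1)=\cL(\mathbf u_2)$. It now suffices to prove that $Q_1=Q_2$ near $0$, since unique continuation then gives $u_1=u_2$ for all pairs.

Next we dilate by a small factor $\ell$. We replace $s_i^j(x)$, $G_i(x,y)$ and $u_i^\alpha(x)$ by $s_i^j(\ell x)$, $\ell^{n-1}G_i(\ell x,\ell y)$ and $\ell^{-|\alpha|}u_i^\alpha(\ell x)$, and keep the same notation. Then \eqref{eq:Gbound} holds uniformly in $\ell$, and hypothesis (1) holds on the ball
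\[
W:=\{|x-2e_n|<2\}.
\]
As $\ell\to0$, the data converge smoothly on bounded sets. Both $Q_i$ tend to one operator with constant coefficients, the normalized metrics $g_i$ tend to the Euclidean metric, and $L_i-\Delta_{g_i}$ has coefficients $O(\ell)$. Both $u_i^\alpha$ tend to the homogeneous polynomial solution that equals $(x')^\alpha I/\alpha!$ on $\{x^n=0\}$.

Write $B_b=\{|x|<b\}$. For each $j\le k+2$, the matrix $(\pa^\beta u_1^\alpha)_{|\alpha|,|\beta|\le j}$ has a unipotent triangular limit, so it is uniformly invertible on $B_1$. A tangential operator of order at most $j$ is thus determined by its values on the $u_1^\alpha$ with $|\alpha|\le j$, and these values can be prescribed. We define a tangential operator $R=R_0+\dots+R_k$ on $B_1$, with $R_j$ homogeneous of order $j$, by
\begin{equation}\label{eq:R}
u_2^\alpha=(1+R)u_1^\alpha,\qquad|\alpha|\le k.
\end{equation}
We write $|R|$ for the norm of its coefficients. These coefficients vanish on $W$, and they tend to $0$ in $C^\infty$ as $\ell\to0$. Our normalizations say that
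\begin{equation}\label{eq:gauge}
R_0=0,\qquad\cL(R\mathbf u_1)=0.
\end{equation}
The operator $Q_2-Q_1$ is tangential, and
\begin{equation}\label{eq:QR}
(Q_2-Q_1)u_1^\alpha=-Q_2Ru_1^\alpha,\qquad|\alpha|\le1.
\end{equation}
Its coefficients are therefore linear combinations of those of $R$ and their first derivatives. So it is enough to show that $R=0$ near $0$.

\subsection{A family of negatively curved metrics}

Introduce the inversion $\hat x=(x-e_n)/|x-e_n|^2$ and the function $t=|\hat x|^2-1$. Outside $W$ we have $|x-e_n|^2\ge1+|x|^2/2$, and hence
\begin{equation}\label{eq:t}
t\le-\frac{|x|^2}{2+|x|^2}\qquad\text{outside }W.
\end{equation}
For $0<\delta\le1/300$ and $\tau\ge1$, define on $\overline B_{1/2}$
\[
\psi=p\log h_\tau(t+\delta)-\log\eps,\qquad r=\frac{e^{-\psi}}{1+t},\qquad\text{where}\quad h_\tau(z)=\int_0^\tau e^{\lambda z}\,d\lambda .
\]

The parameters are chosen in the following order. First, $p\ge100$ is a large number depending only on $k$ and on the limit operator. It is specified in Section \ref{sec:descent}, and we put $\theta=1/p$. Then $\eps$ is taken small, and finally $\ell$ is taken small. The parameters $\delta$ and $\tau$ remain free. \emph{Constants $C$ and $c_0$, and those in the $O$ notation, are independent of $\eps,\ell,\delta,\tau$. Constants $C_*$ may depend on $\eps$ and $\ell$, but not on $\delta$ or $\tau$.}

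For $z\ge-1$ we have
\[
h_\tau\ge\tfrac12,\qquad(\log h_\tau)''\ge0,\qquad(\log h_\tau)'\ge\tfrac25,\qquad h_\tau^{(j)}\le C_jh_\tau^{j+1}.
\]
Indeed, $(\log h_\tau)'$ and $(\log h_\tau)''$ are the mean and the variance of $\lambda$ for the weight $e^{\lambda z}$ on $[0,\tau]$, and the mean is least for $\tau=1$, $z=-1$. For the last bound there are two cases. If $\tau z\ge-1$, then $h_\tau\ge\tau/2$ and $h_\tau^{(j)}\le\tau^jh_\tau$. Otherwise $h_\tau\ge1/(2|z|)$ and $h_\tau^{(j)}\le j!\,|z|^{-j-1}$.

It follows that $r$ is a decreasing function of both $t$ and $\tau$, and that
\begin{gather}
r\le C\eps,\qquad|\pa^\alpha\log r|\le C_\alpha r^{-\theta|\alpha|}\quad(|\alpha|\geq1),\label{eq:r1}\\
r\ge\eps|t|^p/C\ \text{ where }t\le-2\delta,\qquad r\ge\eps/C\ \text{ everywhere if }\tau=1.\label{eq:r2}
\end{gather}
By \eqref{eq:t} and \eqref{eq:r2},
\begin{equation}\label{eq:r3}
r\ge\eps/C\qquad\text{outside }W\cup B_{1/8}.
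\end{equation}
On the other hand, $r\to0$ as $\tau\to\infty$ on the neighbourhood $\{t>-\delta\}$ of $0$.

By \eqref{eq:r1}, $r$ varies by a bounded factor on balls of radius $r^\theta/C$. On a ball $B'$ of radius $b$, Taylor's formula gives, for $|\alpha|<l$,
\begin{equation}\label{eq:interp}
\sup_{B'}|\pa^\alpha f|\le C_l\big(b^{-|\alpha|-n/2}\|f\|_{L^2(B')}+b^{l-|\alpha|}\|f\|_{C^l}\big).
\end{equation}
Take $b=r^\theta/C$ and $l\theta\ge\mu$. We find that, on $B_{1/2}$ or on $B_{1/4}$,
\begin{equation}\label{eq:loss}
|f|\le Ar^\mu\quad\Longrightarrow\quad|\pa^\alpha f|\le C(A+\|f\|_{C^l})\,r^{\mu-\theta|\alpha|}.
\end{equation}

We call $(\delta,\tau)$ \emph{admissible} if
\[
|R|\le r^{k-2}\quad\text{on }\overline B_{1/2}.
\]
In this case \eqref{eq:loss}, \eqref{eq:QR} and \eqref{eq:cliff} show that
\begin{equation}\label{eq:small}
R,\quad Q_2-Q_1,\quad L_2-L_1,\quad g_2-g_1\qquad\text{are }O(r^{k-3}),
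\end{equation}
together with two derivatives of their coefficients.

The coefficients of $R$ vanish on $\{t\ge0\}$ and tend to $0$ in $C^\infty$. Hence $|R|\le o(1)|t|^{p(k-2)}$ as $\ell\to0$. By \eqref{eq:r2}, for small $\ell$ and all $\delta,\tau$ we have
\begin{equation}\label{eq:start}
|R|\le\tfrac12r^{k-2}\qquad\text{where }t\le-2\delta,\text{ and everywhere if }\tau=1.
\end{equation}

Let $\tilde g_i=r^{-2}g_i$, and let $\rho(x,y)$ be the distance for $\tilde g_1$ in $B_{1/2}$. Put
\[
\cT=\big\{(x,y):\ y\in B_{1/4},\ \tfrac12<\rho(x,y)<5r(y)^{-1/10}\big\}.
\]
We give $\cT$ the product metric $\tilde g_1\oplus\tilde g_1$. For a tangent vector $V=(X,Y)$ we write $V^\perp=(X^\perp,Y^\perp)$ for its components normal to the geodesic from $x$ to $y$.

\begin{lemma}\label{lem:geom}
On $\cT$ the function $\rho$ is smooth, and the ratios $r(x)/r(y)$ and $\rho\,r(y)/|x-y|$ lie in $[\frac9{10},\frac{11}{10}]$. Moreover, with $r=r(y)$ and some $c_0>0$,
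\[
\nabla^2\rho(V,V)\ge c_0\,\rho r^2|V^\perp|^2,\qquad|\nabla^2\rho|\le C,\qquad|\Delta_x\rho-\Delta_y\rho|\le Cr^{5/2}.
\]
\end{lemma}

\begin{proof}
Use the coordinates $x=y+r(y)^{1/2}z$. By \eqref{eq:r1}, the metric $r(y)\tilde g_1$ on $\{|z|\le1\}$ is as close as we like to the Euclidean metric in $C^3$, and $\cT$ corresponds to small $|z|$. This gives the first assertions. It also shows that the sublevel sets of $\rho(\cdot,y)$ in question are embedded geodesic balls.

We have $\tilde g_1=e^{2\psi}\hat g$, where $\hat g=(1+t)^2g_1$ tends to the flat metric $|d\hat x|^2$ as $\ell\to0$. For small $\ell$ the Hessian of $t$ for $\hat g$ is at least $\hat g$, and so is that of $\psi$. On a plane with $\hat g$-orthonormal basis $e,e'$, the sectional curvatures satisfy
\[
e^{2\psi}\sec_{\tilde g_1}=\sec_{\hat g}-\hat\nabla^2\psi(e,e)-\hat\nabla^2\psi(e',e')-|d\psi|^2+d\psi(e)^2+d\psi(e')^2\le-1.
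\]
Thus $\sec_{\tilde g_1}\le-r^2/6$. By \eqref{eq:r1}, the curvature tensor of $\tilde g_1$ is $O(r^{2-2\theta})$ and its covariant derivative is $O(r^{3-3\theta})$.

Use a parallel frame along the geodesic, and let $\mathcal R(z)$, $0\le z\le\rho$, be the Jacobi operator. By the second variation formula, $\nabla^2\rho(V,V)$ is the index form of the normal Jacobi field with end values $X^\perp,Y^\perp$. This field differs from $V_0(z)=(1-z/\rho)X^\perp+(z/\rho)Y^\perp$ by $O(\rho^2r^{2-2\theta})|V^\perp|$. The difference vanishes at both ends, so it is orthogonal to the Jacobi field for the index form. Therefore
\[
\nabla^2\rho(V,V)=\frac{|X^\perp-Y^\perp|^2}{\rho}-\int_0^\rho\ip{\mathcal RV_0}{V_0}\,dz+O(\rho^3r^{4-4\theta})|V^\perp|^2 .
\]
The first two inequalities follow, since $\int|V_0|^2dz\ge\rho|V^\perp|^2/6$. Taking traces, we get
\[
\Delta_x\rho-\Delta_y\rho=-\int_0^\rho(1-2z/\rho)\tr\mathcal R(z)\,dz+O(\rho^3r^{4-4\theta}).
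\]
The factor $1-2z/\rho$ has mean zero, so this is $O(\rho^2r^{3-3\theta})=O(r^{5/2})$.
\end{proof}

\subsection{The mixed Green's kernel}

By hypothesis (1), the formulas
\begin{equation}\label{eq:mixed}
K(x,y)=G_1(x,y)\ \text{ if }y\in W,\qquad K(x,y)=G_2(x,y)\ \text{ if }x\in W
\end{equation}
are consistent, and they define a product solution for $x\ne y$. We continue it in two steps.

\begin{lemma}\label{lem:initial}
Let $0<\eta<1$. For small $\ell$ there is a product solution $K_0$ on $\{(x,y)\in B_{1/2}\times B_{1/2}:|x-y|>\eta\}$ that equals $G_1$ for $y\in W$.
\end{lemma}

\begin{proof}
Put $\beta=\eta/100$ and $\Omega_1=\Omega_2=\{e^{-3/\beta}<|\hat x|<3\}$, which is bounded in the variable $x$. For orthogonal unit vectors $\omega,\omega'$ let
\[
\phi_1=\omega\cdot\hat x+\beta\vartheta(\hat x),\qquad\phi_2=-\omega\cdot\hat y+\beta\vartheta(\hat y),\qquad\vartheta(\hat x)=\log|\hat x|+|\hat x|^2+|\omega'\cdot\hat x| .
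\]
The function $\phi_1$ is the maximum of the two functions $(\omega\pm\beta\omega')\cdot\hat x+\beta(\log|\hat x|+|\hat x|^2)$. For the metric $|d\hat x|^2$, their Hessians have positive trace on every $2$-plane. At a critical point of either one we have $\pm\omega'\cdot\hat x<0$, so it is not the larger of the two there. By Lemma \ref{lem:carl} and compactness, $\phi_1$ is a Carleman weight for all $\omega,\omega'$ once $\ell$ is small. The same holds for $\phi_2$.

Let $S$ be the union of the diagonal and $(\Omega_1\setminus W)\times(\Omega_2\setminus W)$. Since $\vartheta<14$, the set $S\cap\{\phi\ge28\beta\}$ misses the diagonal. On this set $|\hat x|$ and $|\hat y|$ lie in $[e^{-2/\beta},1]$, so it is compact. Apply Proposition \ref{prop:hartogs} to \eqref{eq:mixed} with $\sigma'=29\beta$. As $\vartheta>-1$ for $|\hat x|>1/2$, we obtain a product solution $K_\omega$ on
\[
\big\{\tfrac12<|\hat x|,|\hat y|<3,\quad\omega\cdot(\hat x-\hat y)>31\beta\big\}
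\]
that agrees with \eqref{eq:mixed} for $|\hat x|>2$.

Any point of this set can be joined within it to $\{|\hat x|>2\}$. To do so, keep $y$ fixed and move $\hat x$ along a ray orthogonal to $\omega$ on which $|\hat x|$ increases. The same path serves for all nearby $\omega$. Unique continuation along the path shows that $K_\omega(x,y)$ is locally constant in $\omega$, and that it equals $G_1(x,y)$ if $y\in W$. For fixed $(x,y)$ the permitted $\omega$ form a spherical cap, which is connected. Hence the $K_\omega$ fit together on $\{|\hat x-\hat y|>31\beta\}$. Finally, for $x,y\in B_{1/2}$ we have $\frac23<|\hat x|,|\hat y|<2$ and $|\hat x-\hat y|\ge\frac49|x-y|$.
\end{proof}

Using \eqref{eq:r2} and \eqref{eq:r3}, we fix $\eta=\eps/C$ so that $r(y)\ge4\eta$ whenever $\tau=1$ or $y\notin W\cup B_{1/8}$.

\begin{proposition}\label{prop:sweep}
Let $(\delta,\tau)$ be admissible. There is a product solution $K$ on
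\[
O_\tau=\{(x,y)\in B_{1/2}\times B_{1/4}:\rho(x,y)>1\},
\]
smooth up to $\{\rho=1\}$, that equals $G_1$ for $y\in W$ and equals $K_0$ for $y\notin W\cup B_{1/8}$.
\end{proposition}

\begin{proof}
All pairs $(\delta,\tau')$ with $1\le\tau'\le\tau$ are admissible. The distance $\rho$ is continuous and increasing in $\tau'$, and $K_0$ is defined on $O_1$. The slices of $O_{\tau'}$ with $y$ fixed are connected and meet $O_1$. An extension of $K_0|_{O_1}$ to $O_{\tau'}$ is therefore unique, and it has the two stated values. Over $\{|y|>1/8\}$ the extension always exists: use $G_1$ where $y\in W$ and $K_0$ where $r(y)>2\eta$.

By uniqueness, the set of $\tau'$ for which the extension exists is a closed interval. It remains to show that a product solution on $O_{\tau'}$ extends to a neighbourhood of $\{\rho=1\}$. Compactness over $\{|y|\le1/5\}$ then allows us to increase $\tau'$.

Let $z_0=(x_0,y_0)$ satisfy $\rho(z_0)=1$. By Lemma \ref{lem:geom} and \eqref{eq:small}, for the metric $\tilde g_1\oplus\tilde g_2$ we have at $z_0$
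\[
\nabla^2\rho(V,V)\ge c_0r^2|V^\perp|^2-Cr^3|V|^2.
\]
Here $\perp$ now denotes orthogonal projection onto $\ker d_x\rho\oplus\ker d_y\rho$. Choose $\phi_1,\phi_2$ vanishing at $x_0,y_0$, with differentials $d_x\rho,d_y\rho$ there, and with Hessians $c_0r^2(|X^\perp|^2-\frac14|X|^2)$ for $\tilde g_1,\tilde g_2$ respectively. They satisfy \eqref{eq:horm}. On a product $\Omega_1\times\Omega_2$ of small balls we also have
\[
\rho(z)-1\ge\phi(z)+c'|z-z_0|^2\qquad\text{for some }c'>0 .
\]
Fix a short segment from $z_0$ in the direction $(\nabla\phi_1,0)$, along which $\phi>0$ except at $z_0$. Apply Proposition \ref{prop:hartogs} with $S=\{\rho\le1\}$ and with $\sigma<\sigma'<0$ close to $0$. We may take $\Omega'$ so small that the segment leaves $\overline{\Omega'}\times\Omega_2$. The resulting product solution is defined near the whole segment, including $z_0$. It agrees with $K$ near the far end, hence along the segment, hence on $\{\rho>1\}$ near $z_0$.

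Thus each point of $\{\rho=1\}$ is the centre of a ball carrying an extension of $K$. Shrink all these balls by a factor of $3$. If two of the shrunken balls meet, the smaller one lies in both original balls, and it meets $O_{\tau'}$. The two extensions agree on it by unique continuation, so the local extensions fit together.
\end{proof}

\subsection{An estimate for an ultrahyperbolic operator}

Proposition \ref{prop:sweep} gives no bound on $K$. To obtain one, we subtract the second-order equations in $x$ and $y$. The level sets of $\rho$ are characteristic for the resulting operator, and their convexity yields an estimate with no boundary condition on $\{\rho=1\}$.

\begin{proposition}\label{prop:ultra}
Let $(\delta,\tau)$ be admissible, and let $w$ be a smooth matrix function on $\cT\cap\{\rho\ge1\}$ with compact support in that set. Then
\[
\int_{\rho\ge1}\rho(\rho-1)|w|^2\,dx\,dy\le C\int_{\rho\ge1}\rho(\rho-1)\,\mathcal F^2\,dx\,dy,
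\]
where $\mathcal F=|\bar Q_1w|+|\bar L_1w|+|Q_2w|+|L_2w|$.
\end{proposition}

\begin{proof}
In this proof, norms, covariant derivatives, divergences and integrals refer to $\tilde g_1\oplus\tilde g_1$, whose volume element is comparable to $r^{-2n}dx\,dy$. Define the symmetric tensor and vector field
\[
\ba=\tilde g_1^{-1}(x)\oplus\big(-b\,\tilde g_2^{-1}(y)\big),\qquad b=|d_y\rho|_{\tilde g_2}^{-2},\qquad Z=\ba\,d\rho,
\]
and put $\Box v=\Div(\ba\,dv)$. The factor $b$ is chosen so that $Z\rho=0$ exactly. By \eqref{eq:small} and Lemma \ref{lem:geom}, $\ba$ differs from the parallel tensor $\ba_0=\tilde g_1^{-1}\oplus(-\tilde g_1^{-1})$ by $O(r^3)$ in $C^1$. In particular,
\[
\Div Z=\Delta_x\rho-\Delta_y\rho+O(r^3)=O(r^{5/2}).
\]

Put $f=\rho-1$. For a real function $v$, differentiation and $Zf=0$ give
\[
\Div\Big(f\,(Zv)\,\ba\,dv-\tfrac12f\,\ba(dv,dv)Z\Big)=f\,(Zv)\Box v+(Zv)^2+f\,\nabla^2\rho(\ba_0dv,\ba_0dv)+O(fr^{5/2})|dv|^2 .
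\]
The error collects the terms containing $\ba-\ba_0$, $\nabla\ba$ or $\Div Z$. The vector field on the left vanishes on $\{\rho=1\}$. We apply the identity to the real and imaginary parts of the entries of
\[
v=\big(r(x)r(y)\big)^{(n-2)/2}w,
\]
sum, and integrate over $\{\rho\ge1\}$. Lemma \ref{lem:geom} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:mor}
c_0\int f\rho\,r^2|dv^\perp|^2\le\int f^2|\Box v|^2+C\int fr^{5/2}|dv|^2 .
\end{equation}

We need three more inequalities. The first is
\begin{equation}\label{eq:m1}
|\Box v|\le C\big((\ell r+r^3)|dv|+r^{2-2\theta}|v|+r^n\mathcal F\big).
\end{equation}
To see it, note that the covariance of the conformal Laplacian and \eqref{eq:r1} give
\[
\Delta_{\tilde g_i}(r^{(n-2)/2}u)=r^{(n+2)/2}\big(\Delta_{g_i}u+O(r^{-2\theta})u\big).
\]
Moreover, $\Box v=\Delta_{\tilde g_1,x}v-b\Delta_{\tilde g_2,y}v+O(r^3)|dv|$, and $L_i-\Delta_{g_i}$ is a first-order operator with coefficients $O(\ell)$.

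Secondly, the symbols of $\bar Q_1$ and $Q_2$ are uniformly invertible on unit covectors. These operators therefore control the components of $d_xv$ along $d_x\rho$ and of $d_yv$ along $d_y\rho$. Pointwise,
\begin{equation}\label{eq:m2}
r|dv|\le C\big(r|dv^\perp|+r^{2-\theta}|v|+r^n\mathcal F\big).
\end{equation}

Thirdly, fix $y$ and use geodesic polar coordinates in $x$. The weight $f\rho\cdot\rho^{n-1}$ increases with $\rho$, and $v$ vanishes before $\rho$ reaches $5r^{-1/10}$. Integrating inwards along rays, we get
\begin{equation}\label{eq:m3}
\int f\rho\,r^{11/5}|v|^2\le C\int f\rho\,r^2|dv|^2 .
\end{equation}

Combining \eqref{eq:mor}--\eqref{eq:m2}, and using $f\le\rho$ and $\rho\geq1$, we find
\[
\int f\rho\,r^2|dv|^2\le C\int f\rho\Big((\ell^2+r^{1/2})r^2|dv|^2+r^{4-4\theta}|v|^2+r^{2n}\mathcal F^2\Big).
\]
For small $\eps$ and $\ell$, the first two terms on the right are absorbed, the second by \eqref{eq:m3}. A second use of \eqref{eq:m3} gives $\int f\rho\,r^{-9/5}|w|^2\,dx\,dy\le C\int f\rho\,\mathcal F^2\,dx\,dy$, which implies the claim.
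\end{proof}

\subsection{Transfer of solutions}

\begin{proposition}\label{prop:transfer}
If $(\delta,\tau)$ is admissible, then
\[
|u_2^\alpha-(1+R)u_1^\alpha|\le C_*r^k\quad\text{on }B_{1/4},\qquad|\alpha|\le k+2.
\]
\end{proposition}

\begin{proof}
Let $y\in B_{1/4}$, and let $u$ solve $Q_1u=0$ near the ball $\{\rho(\cdot,y)\le1\}$. Take a cutoff $\zeta$ equal to $1$ near that ball and supported in $B_{1/2}$ and in the domain of $u$. Define
\[
T_yu=\int K(x,y)\,\sP_1(\zeta u)(x)\,dx .
\]
This does not depend on $\zeta$, by the equation for $K$ in $x$. With $G_1$ in place of $K$, the integral equals $u(y)$. We claim that
\begin{equation}\label{eq:repro}
T_yu_1^\alpha=u_2^\alpha(y),\qquad T_y\,G_1(x,\cdot)=K(x,y)\quad\text{if }\rho(x,y)>3 .
\end{equation}
To prove this, first take a fixed $\zeta\in C_c^\infty(B_{2/5})$ equal to $1$ on $B_{1/3}$, and let $2/5<|x|<1/2$. In each identity, both sides are annihilated by $Q_2$ on $B_{1/4}$ and agree for $y\in W$. They therefore agree on $B_{1/4}$. Now fix $y$ and take $\zeta$ supported in $\{\rho\le3\}$. Unique continuation in $x$ extends the second identity to $\{\rho>3\}$.

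Put $w=K-G_1$ and
\[
\cA=\sup\big\{r(y)^n|w(x,y)|\ :\ y\in B_{1/4},\ 2\le\rho\le3\big\}.
\]
For $|y|\ge1/8$, either $y\in W$ and $w=0$, or $w=K_0-G_1$ and $|x-y|\ge3\eta$. Hence
\begin{equation}\label{eq:lateral}
|w|+|\pa w|\le C_*\qquad\text{on }\cT\cap\{\rho\ge1,\ |y|>1/8\},
\end{equation}
and in particular $\cA$ is finite.

Let $\zeta_0$ be a smooth function equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Write $r=r(y)$, and let $B'$ be the closed ball with centre $y$ and radius $4r$. For a solution $u$ near $B'$, the choice $\zeta=\zeta_0(\rho(\cdot,y))$ gives
\[
|T_yu-u(y)|\le C\cA\,r^{-1}\sup_{B'}|u|.
\]
Let $u^\sharp$ be the linear combination of the columns of the $u_1^\alpha$, $|\alpha|\le k$, that has the same tangential $k$-jet at $y$ as $u$. By the equation, the full $k$-jets agree. Thus $|u-u^\sharp|\le Cr^{k+1}\|u\|_{C^{k+1}(B')}$ on $B'$. Also $T_yu^\sharp=u(y)+Ru(y)$, by \eqref{eq:repro} and \eqref{eq:R}. We conclude that
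\begin{equation}\label{eq:taylor}
|T_yu-u(y)-Ru(y)|\le C\cA\,r^k\|u\|_{C^{k+1}(B')} .
\end{equation}
In view of \eqref{eq:repro}, it remains to show that $\cA\le C_*$.

Apply \eqref{eq:taylor} to $u=G_1(x,\cdot)$, where $1\le r^{1/10}\rho(x,y)\le4$. Then $|x-y|$ is comparable to $r^{9/10}$. By \eqref{eq:Gbound}, \eqref{eq:repro}, admissibility and the choice of $k$,
\begin{equation}\label{eq:outer}
|w(x,y)|\le C(1+\cA)\,r^{k-2-\frac9{10}(n+k)}\le C(1+\cA)\,r^8 .
\end{equation}
On $\cT\cap\{\rho\ge1\}$ we have $\bar Q_1w=\bar L_1w=0$. By \eqref{eq:small} and \eqref{eq:Gbound}, the functions $Q_2w=(Q_1-Q_2)G_1$ and $L_2w=(L_1-L_2)G_1$ are $O(r^{k-n-4})$ there. The interior estimate for $\bar L_1+L_2$ on the ball $B''\subset\R^{2n}$ of radius $r/10$ about a point reads
\begin{equation}\label{eq:interior}
|w|+r|\pa w|\le Cr^{-n}\|w\|_{L^2(B'')}+Cr^{k-n-2}.
\end{equation}

Now apply Proposition \ref{prop:ultra} to $\zeta_0(r(y)^{1/10}\rho)\,\zeta_1(y)\,w$, where $\zeta_1\in C_c^\infty(B_{1/4})$ equals $1$ on $B_{1/5}$. The first and second coordinate derivatives of the first cutoff are $O(r^{-1})$ and $O(r^{-2})$. By \eqref{eq:outer} and \eqref{eq:interior}, the terms of $\mathcal F$ that contain them are at most $C(1+\cA)r^6$. The terms containing derivatives of $\zeta_1$ contribute at most $C_*$, by \eqref{eq:lateral} and \eqref{eq:r3}. The remaining terms are $O(r^{k-n-4})$. Since $\rho\le5r^{-1/10}$ and $r\le C\eps$, we obtain
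\[
\|w\|_{L^2(\{3/2\le\rho\le4,\ |y|<1/5\})}\le C_*+C\eps\cA .
\]
By \eqref{eq:interior} and \eqref{eq:lateral}, this gives $\cA\le C_*+C\eps\cA$. As $C$ is independent of $\eps$ and $\ell$, we may assume that $C\eps\le1/2$. Then $\cA\le2C_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:descent}

Proposition \ref{prop:transfer} says that $1+R$ almost maps solutions of the first equation to solutions of the second. We now show that this forces $R$ itself to be small.

\begin{proposition}\label{prop:improve}
If $p$ is large enough, then $|R|\le C_*r^{k-1}$ on $B_{1/4}$ for all admissible $(\delta,\tau)$.
\end{proposition}

\begin{proof}
Call a quantity \emph{negligible} if it is bounded on $B_{1/4}$ by $C_*r^{k-d\theta}$ for all admissible pairs, where $d$ depends only on $k$ and on the limit operator. The functions below are smooth and independent of $\delta$ and $\tau$. By \eqref{eq:loss}, their derivatives of a fixed order are negligible whenever they are. We shall show in finitely many steps that $R$ is negligible. It then suffices to take $p$ larger than the final value of $d$.

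For a differential operator $A$, let $\red A$ be the unique tangential operator such that $A-\red A$ has the form $A'Q_1$. Its order does not exceed that of $A$. On principal symbols, with $\kappa=\kappa_1$,
\[
\red\Big(\sum_jb_j(\xi')\xi_n^j\Big)=\sum_jb_j(\xi')\big(-\kappa(\xi')\big)^j .
\]
A scalar quadratic form $b$ satisfies $\red b=0$ exactly when it is a multiple of $|\xi|^2_{g_1}$.

By Proposition \ref{prop:transfer}, $L_2(1+R)u_1^\alpha$ is negligible for $|\alpha|\le k+2$. Hence the coefficients of $\red(L_2(1+R))$ are negligible. We have
\[
L_2(1+R)=(1+R)L_1+[L_1,R]+(L_2-L_1)+(L_2-L_1)R,
\]
and the last term is $O(r^{2k-6})$ by \eqref{eq:small}. Therefore
\begin{equation}\label{eq:inter}
\red\big([L_1,R]+L_2-L_1\big)\quad\text{is negligible}.
\end{equation}

We identify $R_j$ with its symbol, a matrix polynomial of degree $j$ in $\xi'$, and we argue by descending induction on $j$. Suppose that $R_{j+1},\dots,R_k$ are negligible, where $1\le j\le k$. Since $L_1$ has scalar principal part, $[L_1,R_i]$ has order at most $i+1$. The part of degree $j+1$ in \eqref{eq:inter} thus shows that
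\begin{equation}\label{eq:transport}
\cX R_j\ \text{ is negligible if }j\ge2,\qquad\cX R_1+\red b\ \text{ is negligible if }j=1 .
\end{equation}
Here $b=|\xi|^2_{g_2}-|\xi|^2_{g_1}$ is a real quadratic form, and
\[
\cX f=2\red\Big(\sum_{i,l} g_1^{il}\xi_l\,\frac{\pa f}{\pa x^i}\Big)+(\text{a linear term of order zero in }f).
\]

\medskip\noindent\textbf{The case $n\ge3$.}
We use the classical prolongation argument for systems of finite type; cf.\ \cite{Smi}. Let $\cD$ be a real linear first-order system whose principal part tends, as $\ell\to0$, to a system $\cD_0$ with constant coefficients. Suppose that $\cD_0$ has no non-zero homogeneous polynomial solution of some degree $l\ge1$. We claim that if $f=0$ on $W$ and $\cD f$ is negligible, then $f$ is negligible.

Indeed, the hypothesis says that the linear map $\pa^lf\mapsto\pa^{l-1}\cD_0f$ is injective. For small $\ell$ we therefore have
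\[
|\pa^lf|\le C_*\Big(|\pa^{l-1}\cD f|+\sum_{i<l}|\pa^if|\Big).
\]
Join $y\in B_{1/8}\setminus W$ to the sphere $\{t=0\}$ by a segment directed towards $e_n$. This segment stays in $B_{1/4}$, we have $r\le r(y)$ along it, and $f$ vanishes to infinite order at its end. Gronwall's inequality gives the required bound at $y$. At all other points the bound follows from \eqref{eq:r3} or from $f=0$. This proves the claim.

The limit of the principal part of $\cX$ is $\cX_0f=2(\xi'\cdot\pa_{x'}f-(\pa_nf)\kappa(\xi'))$, where now $\kappa$ is constant and $\kappa(\xi')^2=-|\xi'|^2$. Its symbol at $z\in\bC^n\setminus0$ is right multiplication by $2(\xi'\cdot z'-z_n\kappa(\xi'))$. We have
\[
\big(\xi'\cdot z'-z_n\kappa(\xi')\big)\big(\xi'\cdot z'+z_n\kappa(\xi')\big)=(\xi'\cdot z')^2+z_n^2|\xi'|^2 .
\]
This is a non-zero polynomial in $\xi'$, because $n-1\ge2$. So the symbol is injective on matrix polynomials of any given degree. By the Nullstellensatz, the ideal of its maximal minors contains all monomials of high degree in $z$. Each such minor, viewed as a differential operator, annihilates the solutions of $\cX_0f=0$. Hence $\cX_0$ has no non-zero homogeneous polynomial solutions of high degree in $x$. The claim, with $\cD=\cX$, settles the case $j\ge2$.

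Now let $j=1$. The reductions of real scalar quadratic forms make up a real vector bundle $\mathcal B$. By \eqref{eq:transport} and \eqref{eq:gauge},
\[
\cD R_1:=\big(\cX R_1\bmod\mathcal B,\ \ d\,\cL(R_1\mathbf u_1)\big)
\]
is negligible. Let $f$ be a homogeneous polynomial solution of the limit system, of high degree in $x$. Put
\[
\Gamma f=|\xi'|^2\big(f-N^{-1}(\tr f)I\big)+N^{-1}\tr\big(f\kappa(\xi')\big)\kappa(\xi').
\]
For each real $\xi'\neq0$, the map $|\xi'|^{-2}\Gamma$ is the projection onto $\{f:\tr f=\tr(f\kappa(\xi'))=0\}$ along the span of $I$ and $\kappa(\xi')$. Both spaces are invariant under right multiplication by $\kappa(\xi')$. So $\Gamma$ commutes with $\cX_0$, and it annihilates $\mathcal B$. Hence $\cX_0\Gamma f=0$, and the previous paragraph gives $\Gamma f=0$.

By \eqref{eq:prop}, it follows that $f=\red(v\cdot\xi)$ for a complex vector field $v$. The second equation of the limit system becomes $d\re v=0$, so $\re v=0$. The first says that $\im v$ is a conformal Killing field of $\R^n$. Such fields have degree at most $2$ when $n\geq3$. Thus $f=0$, and the claim shows that $R_1$ is negligible.

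\medskip\noindent\textbf{The case $n=2$.}
Set $\xi'=1$, so that $R_j$ is a single matrix. Let $\xi^+$ and $\xi^-=\overline{\xi^+}$ be the null covectors of $g_1$ with first component $1$. Let $\pi_\pm$ be the spectral projections of $-\kappa$ for the eigenvalues $\xi_2^\pm$, and put $Y_\pm=2\sum g_1^{il}\xi^\pm_l\pa_i$. Then
\[
(\cX R_j)\pi_\pm=Y_\pm(R_j\pi_\pm)+O(|R_j|),\qquad(\red b)\pi_\pm=b(\xi^\pm)\pi_\pm .
\]
For $j\ge2$ put $f=(R_j\pi_+,\overline{R_j\pi_-})$. For $j=1$ put $a_\pm=\frac2N\tr(R_1\pi_\pm)$ and
\[
f=\big(R_1\pi_+-a_+\pi_+,\ \ \overline{R_1\pi_--a_-\pi_-},\ \ a_+-\overline{a_-}\big).
\]
In the latter case the terms containing $b$ cancel from $Y_+f$, because $b$ is real. Also, $f$ vanishes at a point exactly when $R_1=\red(v\cdot\xi)$ there with $v$ real, and then $\cL(R_1\mathbf u_1)=v+o(1)|v|$ as $\ell\to0$. In both cases, \eqref{eq:gauge} and \eqref{eq:transport} therefore give
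\[
|R_j|+|Y_+f|\le C_*\big(|f|+r^\mu\big),\qquad\mu=k-d\theta .
\]

In a suitable isothermal coordinate $z$, the field $Y_+$ is a non-vanishing multiple of $\pa_{\bar z}$. For real $\phi$ and compactly supported $u$, integration by parts gives the standard inequality
\[
\int(\Delta\phi)\,e^{2\phi}|u|^2\le2\int e^{2\phi}|\pa_{\bar z}u|^2.
\]
Apply it with $u=\zeta_1f$ and $\phi=\mu\psi+\Lambda t$, where $\zeta_1$ is the cutoff used above. By the proof of Lemma \ref{lem:geom}, $\psi$ is subharmonic and $t$ is strictly subharmonic. A large $\Lambda$, independent of $\delta$ and $\tau$, thus absorbs the term $C_*|f|$. The derivatives of $\zeta_1$ are harmless by \eqref{eq:r3}. We obtain $\|r^{-\mu}f\|_{L^2(B_{1/5})}\le C_*$. By \eqref{eq:interp} and \eqref{eq:r3}, $f$ is negligible, and hence so is $R_j$.

\medskip
Since $R_0=0$, the induction proves the proposition in all dimensions.
\end{proof}

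We can now finish the proof of Theorem \ref{thm:local}. The parameters $p,\eps,\ell$ are fixed from here on. Suppose that $R$ vanishes on no neighbourhood of $0$. For each $\delta$, the pair $(\delta,1)$ is admissible by \eqref{eq:start}. The pair $(\delta,\tau)$ is not admissible for large $\tau$, since $r\to0$ on $\{t>-\delta\}$. Take the largest admissible $\tau$. For this value there is a point $y_\delta\in\overline B_{1/2}$ with
\[
|R(y_\delta)|=r(y_\delta)^{k-2}.
\]
This point lies outside $W$, and $t(y_\delta)>-2\delta$ by \eqref{eq:start}. By \eqref{eq:t}, $y_\delta\to0$ as $\delta\to0$. Since $R(0)=0$, it follows that $r(y_\delta)\to0$. But Proposition \ref{prop:improve} gives $1\le C_*r(y_\delta)$, a contradiction. Hence $R=0$ near $0$, and $Q_1=Q_2$ there by \eqref{eq:QR}. \qed

\section{Recovering smooth data from the Cauchy data}\label{sec:global}

In Section \ref{sec:ext} we attach a common exterior region to the two manifolds, as in \cite{LTU,Val1,OA1}. In Section \ref{sec:proofB} we match their points by the values of solutions with sources in that region, following \cite{LLS1,OA1,OA2}. The remaining results are deduced in Section \ref{sec:proofC}.

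\subsection{Green's operators on extended manifolds}\label{sec:ext}

Assume \eqref{eq:hyp} with $c=1$, and take the charts and frames of Theorem \ref{thm:A} near a point of $\sU$. Extend $g_1$, $\gamma_1$, $P_1$, the chirality operator $\Pi_1$ and the frame to small negative $x^n$. This is possible because $\gamma_1$ and $\Pi_1$ are constant in suitable orthonormal frames. Choose a small function $b\ge0$ of $x'$ with compact support, such that $\{b>0\}$ is non-empty and connected. Enlarge $M_i$ to a manifold $\tilde M_i$ by moving its boundary to $\{x^n=-b(x')\}$, and put
\[
U=\{-b(x')<x^n<0\}.
\]
On both manifolds we use the local form $\sP_1$ for $x^n<0$. On the new part of the boundary we use the bundle $\bV^-$ defined by $\gamma_1$ and $\Pi_1$. By Theorem \ref{thm:A}, this defines smooth Dirac systems on $\tilde M_1$ and $\tilde M_2$, in the sense of Remark \ref{rem:systems}.

We can make both systems invertible. Take $0\le\beta\in C_c^\infty(U)$ with $\beta\not\equiv0$, and add $\lambda\beta$ to both local forms. If $\lambda=i$, an element $u$ of the kernel has $\int\beta|u|^2dx=0$, so $u=0$ by unique continuation. By the analytic Fredholm theorem, both systems are then invertible for all real $\lambda$ outside a discrete set. We fix such a $\lambda$ and denote the Green's operators by $G_i$. We also fix a non-empty open set $U_0\Subset U$. By a \emph{source} we shall mean an element of $C_c^\infty(U_0,\bC^N)$.

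\begin{proposition}\label{prop:agree}
For every source $f$, we have $G_1f=G_2f$ on $U$.
\end{proposition}

\begin{proof}
The restriction of $u_1=G_1f$ to $M_1$ is a solution, and $\bB^+u_1$ is supported in $\operatorname{supp}b$. By \eqref{eq:hyp}, there is a solution $u_2$ on $M_2$ with the same values on $\sU$ and with $\bB^+u_2=0$ outside $\sU$. By Theorem \ref{thm:A}, $u_1$ and $u_2$ have the same Taylor series along $\{x^n=0\}$. Extend $u_2$ to $\tilde M_2$ by $u_1$. The result is smooth and solves the boundary value problem that defines $G_2f$.
\end{proof}

Part (1) of the next lemma rests on a duality argument of Malgrange \cite{Mal}.

\begin{lemma}\label{lem:jets}
Let $f$ range over the sources.
\begin{enumerate}
\item[(1)] At finitely many distinct interior points, in any charts and frames, the tangential derivatives of $G_if$ up to a given order take arbitrary values.
\item[(2)] At a point $z\in\pa\tilde M_i$, the values $G_if(z)$ fill $\bV^-_z$.
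\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T$ be a linear combination of tangential derivatives of point masses that annihilates all $G_if$. The distribution $S:f\mapsto T(G_if)$ solves $\sP_i^tS=T$ in the interior and vanishes on $U_0$. The complement of the given points is connected, so $S$ is supported at those points by unique continuation. If $S\ne0$, the highest power of $\pa_n$ in $\sP_i^tS$ exceeds that in $S$ by one, as $s^n$ is invertible. Since $T$ is tangential, we get $S=0$ and $T=0$.

(2) Let $e$ be a linear functional on $\bV_z^-$ that annihilates these values. Put $S(f)=e(G_if(z))$ for all smooth $f$. In the interior, $S$ solves $\sP_i^tS=0$ and vanishes on $U_0$, so it vanishes. By continuity, $S(f)=0$ whenever $f$ is flat at the boundary. By Borel's lemma, every section of $\bV^-$ is the boundary value of a smooth $u$ with $\sP_iu$ flat. Then $e(u(z))=S(\sP_iu)=0$, so $e=0$.
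\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:proofB}

Call an interior point of $\tilde M_1$ \emph{matched} if it has a neighbourhood carrying a diffeomorphism $F$ onto an open subset of the interior of $\tilde M_2$, and a bundle isomorphism $J$ covering $F$, such that
\begin{equation}\label{eq:match}
(G_2f)\circ F=J\,G_1f\qquad\text{for all sources }f.
\end{equation}
By Lemma \ref{lem:jets}(1), this condition determines $F$ and $J$ at each point, and it makes $F$ injective on the set of matched points. By Proposition \ref{prop:agree}, the points of $U$ are matched, with $F=\id$ and $J=I$. Let $\cW$ be the component of the set of matched points that contains $U$.

\begin{lemma}\label{lem:match}
Identify the bundles over $\cW$ and $F(\cW)$ by $J$. Then $\sP_1=\sP_2$ on $\cW$, and $G_1=G_2$ on $\cW\times\cW$. In particular, $F$ is conformal on $\cW$.
\end{lemma}

\begin{proof}
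Outside $\overline{U_0}$, the tangential operator $Q_2-Q_1$ annihilates all $G_1f$. It vanishes by Lemma \ref{lem:jets}. Hence $\sP_2=H\sP_1$ on $\cW$, where $H$ is a bundle map equal to $I$ on $U$. Taking adjoints gives $\sP_2=\sP_1H^*$. For $u=G_1f$ we get $\sP_1(H^*u-u)=f-f=0$, so $H^*u=u$ by unique continuation. These sections span the fibres, and so $H=I$.

For $h\in C_c^\infty(\cW)$, the section $G_1h-G_2h$ now solves the homogeneous equation on $\cW$. It vanishes on $U_0$, by \eqref{eq:match} and the symmetry of the $G_i$. Hence it vanishes on $\cW$. Conformality follows from \eqref{eq:cliff}.
\end{proof}

We next find metrics for which $F$ is an isometry. Two sources $f,f'$ define the \emph{current}
\[
\sum_j(G_if')^*s_i^j(G_if)\,\pa_j\otimes|dx|,
\]
a smooth vector density on $\tilde M_i$ that does not depend on the chart or frame. By Lemma \ref{lem:jets}, the currents span the complexified tangent space at each interior point. At a boundary point they are all tangent to the boundary, since $\gamma(\nu)\bV^-\perp\bV^-$. They are not all zero there, since tangential Clifford multiplication preserves $\bV^-$.

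By compactness, there are finitely many pairs of sources whose currents have no common zero on either manifold. Given a metric $g$ in the conformal class of $\tilde M_i$, write these currents as $X_l\,dV_g$ and put
\[
g_i^\sharp=\Big(\sum_l|X_l|_g^2\Big)^{1/(n-1)}g .
\]
This metric is smooth up to the boundary and independent of the choice of $g$. By Lemma \ref{lem:match}, $F$ carries currents to currents on $\cW$. Therefore $F^*g_2^\sharp=g_1^\sharp$ there. In the rest of this subsection we use these metrics.

\begin{lemma}
The map $F$ is an isometry from the interior of $\tilde M_1$ onto the interior of $\tilde M_2$.
\end{lemma}

\begin{proof}
Suppose that points $x_l\in\cW$ converge to an interior point $x\notin\cW$. Passing to a subsequence, we may assume that $F(x_l)$ tends to a point $z$ and that $dF(x_l)$ tends to a linear isometry. This isometry carries the currents at $x$ to those at $z$. The latter therefore span the tangent space, so $z$ is an interior point.

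For large $l$, the distance $d_l$ from $x_l$ to the complement of $\cW$ is much smaller than the injectivity radii at $x_l$ and $F(x_l)$, and than the distances of these points to the boundaries. The geodesic ball $B$ with centre $x_l$ and radius $d_l$ lies in $\cW$, and its boundary contains a point $x_0\notin\cW$. On $B$ we have $F=\exp\circ\,dF(x_l)\circ\exp^{-1}$. This formula extends $F|_B$ to a diffeomorphism $F_0$ near $\overline B$.

We have $x_0\notin U$. Also $F_0(x_0)\notin U$, since $F$ is injective and equals the identity on $U$. So all $G_if$ solve the homogeneous equations on fixed neighbourhoods of these two points. By Lemma \ref{lem:jets}, a generic choice of $N$ sources gives solutions that form a frame at $x_0$ and at $F_0(x_0)$. Use these frames, together with charts related by $F_0$. Then $F$ and $J$ are the identity on $B$ near $x_0$. Lemmas \ref{lem:match} and \ref{lem:jets} give the two hypotheses of Theorem \ref{thm:local}. That theorem shows that $x_0$ is matched, so $x_0\in\cW$. This is a contradiction.

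Thus $\cW$ is the whole interior of $\tilde M_1$. Exchanging the two manifolds shows that $F$ is onto.
\end{proof}

The isometry $F$ extends to the metric completions $\tilde M_i$. It preserves the distance to the boundary and commutes with the normal geodesic flow. Hence it is a diffeomorphism up to the boundary.

To extend $J$, let $z\in\pa\tilde M_1$. Choose sources $f_l$ such that the vectors $G_1f_l(z)$ form a basis of $\bV_z^-$. Let $\xi_0,\xi_1$ be non-vanishing one-forms near $z$, with $\xi_0$ conormal and $\xi_1\perp\xi_0$ at $z$. The sections
\[
G_1f_l,\qquad s_1(\xi_0)^{-1}s_1(\xi_1)\,G_1f_l
\]
form a frame near $z$. By Lemma \ref{lem:match}, $J$ maps them to $G_2f_l$ and $s_2(F_*\xi_0)^{-1}s_2(F_*\xi_1)G_2f_l$, which are smooth up to the boundary. So $J$ extends smoothly, and by symmetry so does $J^{-1}$. At points of the original boundary that have not been moved, the two groups of sections span $\bV^-$ and $\bV^+$. Hence $J\bV_1^\pm=\bV_2^\pm$ there.

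Since $F$ is the identity on $\overline U$, it maps $M_1$ onto $M_2$. On $\{b>0\}\subset\sU$ we have $F=\id$ and $J=\chi$. Lemma \ref{lem:match} gives \eqref{eq:equiv}.

It remains to identify $F$ and $J$ on all of $\sU$. Let $u_1,u_2$ be solutions on $M_1,M_2$ whose Cauchy data correspond under \eqref{eq:hyp}. The solution $Ju_1-u_2$ vanishes on $\{b>0\}$, and hence everywhere. Thus
\[
u_2(F(x))=J(x)\chi^{-1}u_2(x),\qquad x\in\sU .
\]
Fix $x\in\sU$ and $0\neq e\in\bE_{\pm\xi'}$ at $x$. Lemma \ref{lem:osc}, in coordinates centred at $x$, provides such solutions with $u_2(x)\to e$ and with $u_2\to0$ at any other given point. It follows that $F(x)=x$ and $J(x)\chi^{-1}e=e$. As $\bE_{\xi'}\oplus\bE_{-\xi'}$ is the whole fibre, $J(x)=\chi$. \qed

\subsection{Proof of Theorem \ref{thm:C} and the corollaries}\label{sec:proofC}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Pull the second set of data back by $F$ and rescale it by \eqref{eq:conf}. Then \eqref{eq:equiv} becomes
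\[
D_1-m_1=\Phi^*(\bar D_2-m')\Phi,\qquad m'=e^\varphi\,m_2\circ F,
\]
where $\Phi^*$ is the pointwise adjoint. Write $\Phi=\Psi H$ with $\Psi$ unitary and $H$ positive. On $\sU$ we have $e^\varphi=c$, so $\Phi=\chi$ and $H=I$ there. Transport the rescaled Dirac bundle to $\cE_1$ by $\Psi$, and call the result $(\gamma',\nabla',D')$. Thus $D_1-m_1=H(D'-m')H$.

The symbols give $\gamma_1(\xi)=H\gamma'(\xi)H$. Squaring this for unit $\xi$, we get $\gamma'(\xi)H^2\gamma'(\xi)^{-1}=H^{-2}$. Taking positive square roots gives
\begin{equation}\label{eq:axial}
\gamma'(\xi)H\gamma'(\xi)^{-1}=H^{-1},
\end{equation}
and hence $\gamma'=\gamma_1$. Write $\nabla=\nabla^1$. Then $\nabla'=\nabla+a$, where the one-form $a$ is skew-Hermitian and commutes with Clifford multiplication. In an orthonormal frame, with $\gamma^j=\gamma_1(e_j)$, the terms of order zero give
\begin{equation}\label{eq:zero}
\sum_j\gamma^jH^{-1}(\nabla_jH+a_jH)=m'H^2-m_1 .
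\end{equation}
The endomorphisms $H$, $\nabla_jH$ and $a_j$ commute with all products $\gamma^i\gamma^l$. Conjugation by $\gamma^i\gamma^l$, $i\ne l$, therefore fixes the right side of \eqref{eq:zero}. It changes the signs of the terms $j=i,l$ on the left and fixes the others.

If $n\ge3$, the $n$ terms on the left have distinct non-trivial sign patterns. So each of them vanishes, and so does the right side. Thus $\nabla H=-aH$, and taking adjoints gives $\nabla H=Ha$. It follows that $\nabla(H^2)=HaH-HaH=0$. Since $H=I$ on $\sU$, we get $H=I$ everywhere. Then $a=0$ and $m'=m_1$.

If $n=2$, the same conjugation shows that both sides of \eqref{eq:zero} vanish. Where $m_1\ne0$, the endomorphism $H$ is then a scalar, which equals $1$ by \eqref{eq:axial}. By density, $H=I$ and $m'=m_1$. Now $\sum\gamma^ja_j=0$, and anticommuting with $\gamma^j$ gives $a_j=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spin}]
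The equivalence in \cite{Val1} is a unitary map $\chi=\chi_S\otimes\chi_E$ that preserves the chiral splittings and the Cauchy data. Here $\chi_S$ is induced by an orientation-preserving isometry $O$ of the tangent bundles over $\sU$. The only unit vectors whose Clifford multiplication interchanges $\bV^\pm$ are $\pm\nu$, so $O\nu_1=\pm\nu_2$.

Suppose that the sign is negative on an open set. On that set, Theorem \ref{thm:C} applies to $D_{A_1}-m$ and $-D_{A_2}+m$, the latter with Clifford multiplication $-\gamma_2$. It gives $m=-e^\varphi m$, which is absurd. Hence \eqref{eq:hyp} holds, and Theorem \ref{thm:C} provides $F$ and $\Phi$.

Since $\Phi=\chi$ on $\sU$, we have $dF=O$ there, so $F$ preserves orientation. The first spin structure and the pull-back of the second differ by a flat line bundle $L_0$ with holonomy in $\{\pm1\}$. Thus $\bS_1\cong F^*\bS_2\otimes L_0$ as Dirac bundles. We may now view $\Phi$ as a parallel section of $\operatorname{End}(F^*\bS_2)\otimes\operatorname{Hom}(L_0\otimes E_1,F^*E_2)$. At a point of $\sU$ it lies in the parallel subbundle $\id\otimes\operatorname{Hom}(L_0\otimes E_1,F^*E_2)$. Therefore $\Phi=\id\otimes\Phi_E$ everywhere, with $\Phi_E$ unitary and parallel.
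\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MIT}]
We first show that $\mu=dS_{g_2}/dS_{g_1}$ is constant when $n\ge3$. Let $v,v'$ be oscillating sections on $M_1$ as in Lemma \ref{lem:osc}, with the same $\xi'$ and with amplitudes $e,e'$. Their construction does not involve the boundary condition. They differ by $O(\lambda^{-l})$ from the solutions on $M_1$ with the same MIT data.

The solutions on $M_2$ with these MIT data thus have boundary values $\chi v+O(\lambda^{-l})$ and $\chi v'+O(\lambda^{-l})$ on $\sU$. Outside $\sU$ their boundary values are $O(\lambda^{-l})$, by pseudolocality. Extend $\mu$ so that it is independent of $x^n$. Green's formula, first on $M_1$ and then on $M_2$, gives
\[
\int_{M_1}\ip{\gamma_1(d\mu)v}{v'}\,dV_{g_1}=-\int_{\sU}\mu\,\ip{\gamma_1(\nu)v}{v'}\,dS_{g_1}+O(\lambda^{-l})=O(\lambda^{-l}).
\]
The coefficient of $\lambda^{-1}$ shows that $\gamma_1(d\mu)\bE_{\xi'}\perp\bE_{\xi'}$. At a given point, choose $\xi'\perp d\mu$. Then $\gamma_1(d\mu)$ commutes with $\kappa(\xi')$ and preserves $\bE_{\xi'}$. Hence $d\mu=0$.

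So $\mu$ is constant in all cases, and $\chi$ also intertwines the adjoint maps $\Theta^-$. On $\cE_i\oplus\cE_i$ consider
\[
\hat P_i(u,v)=(P_iv,P_iu),\qquad\hat\bV_i^\pm=\bW_i^\pm\oplus\bW_i^\mp .
\]
This is an operator of Dirac type with a chiral splitting. Its Cauchy data are the direct sum of the graphs of $\Theta^+$ and $\Theta^-$. Theorem \ref{thm:B}, applied with $\chi\oplus\chi$, gives $F$ and $\hat J$.

Let $P_1u=0$. By unique continuation from $\sU$, we have $\hat J(u,0)=(u',0)$ and $\hat J(0,u)=(0,u')$ for one and the same solution $u'$. The values of such $u$ span the interior fibres, by Lemma \ref{lem:jets} for $\hat P_1$. Hence $\hat J=J\oplus J$, and $J$ satisfies \eqref{eq:equiv}. The proof of Theorem \ref{thm:C} used only \eqref{eq:equiv} and the values of $F$ and $J$ on $\sU$, so it applies as well.
\end{proof}

Finally, we show why Theorem \ref{thm:C} needs a mass term in dimension $2$.

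\begin{example}\label{ex}
Let $n=2$, and let $b$ be a real function supported in an oriented interior disc. Put $J=\exp(ib\,\gamma^1\gamma^2)$, which is Hermitian and equal to $I$ near the boundary. Then
\[
JDJ=D-i\gamma(*db).
\]
The right side is the Dirac operator of the unitary connection $\nabla-i*db$. It has the same Cauchy data as $D$, although the two curvatures differ by $-i\,d*db$.
\end{example}

\end{document}
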